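\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Nz}{\mathbb{N}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qz}{\mathbb{Q}}
\newcommand{\Rz}{\mathbb{R}}
\newcommand{\Cz}{\mathbb{C}}
\newcommand{\Hz}{\mathbb{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\Re}{\operatorname{Re}}
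\renewcommand{\Im}{\operatorname{Im}}

\title[A H\"older Theorem for $q$-Hypergeometric Series]{A H\"older Theorem for $q$-Hypergeometric Series:\\ Differential Equations in $q$ and Modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$q$-hypergeometric series; differential transcendence; Nahm sums; Appell--Lerch series; vector-valued modular forms; quantum modular forms}
\subjclass[2020]{33D15, 12H05, 11F37, 11F99, 39A13}

\begin{document}

\begin{abstract}
We prove that a convergent $q$-hypergeometric series with any number of summation variables, regarded as a function of $q$, either is modular or satisfies no algebraic differential equation. Here ``modular'' means built from vector-valued modular forms, of arbitrary weight and monodromy, with elementary coefficients. The theorem covers Eulerian series, Nahm sums of every rank, and the generalized Zwegers $\mu$-function at torsion points. It follows that one divergent radial expansion at a root of unity forces differential transcendence. The proof uses real quadratic fixed points of the modular group to attach a Lie algebra of symmetries to the series, and shows that the series is modular when this Lie algebra has finite dimension.
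\end{abstract}

\maketitle

\section{Introduction}

We write $\Nz=\{0,1,2,\dots\}$, $\Hz$ for the upper half-plane, and $\e(z):=\exp(2\pi\ii z)$. For $\tau\in\Hz$ and $c\in\Cz$ we put $q:=\e(\tau)$, $q^c:=\e(c\tau)$, $\partial:=d/d\tau$, and
\[
(x)_\infty=(x;q)_\infty:=\prod_{j\ge0}\big(1-xq^j\big),\qquad
(x)_n:=\prod_{j=0}^{n-1}\big(1-xq^j\big),\qquad
\eta:=q^{1/24}(q)_\infty .
\]
The usual Eisenstein series are $E_2$, $E_4$, $E_6$. Let $F_N:=\Cz(q^{1/N})$, and let $\cP_N$ be the ring of products of an element of $F_N$ and a holomorphic function of $q^{1/N}$ on the unit disc. A \emph{$q$-series} is an element of some $\cP_N$.

Ramanujan's last letter asks how far a series in Eulerian form can be from a theta function. The three series
\[
\sum_{n\ge0}\frac{q^{n^2}}{(q)_n},\qquad
\sum_{n\ge0}\frac{q^{n^2}}{(-q)_n^2},\qquad
\sum_{n\ge0}\frac{q^{3n^2}}{(q)_n}
\]
look alike. Up to a power of $q$, the first is modular, the second is mock modular \cite{Zw}, and the third is not modular \cite{Za}. Zwegers explained the second by his $\mu$-function. Shibukawa and Tsuchimi \cite{ST} identified $\mu$ as a resummed solution of a $q$-difference equation, which led them to the deformation
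\[
\mu(u,v;\alpha):=\frac{e^{\pi\ii\alpha(u-v)}}{\vartheta_{11}(v)}\sum_{n\in\Zz}(-1)^n\e\big((n+\tfrac12)v\big)q^{\frac{n(n+1)}2}\frac{(\e(u)q^{n+1})_\infty}{(\e(u)q^{n-\alpha+1})_\infty},
\]
where $\vartheta_{11}$ is the odd Jacobi theta function. They obtained modular properties for integer $\alpha$. Difference equations give an unlimited supply of such series, and one would like an intrinsic property that separates the modular ones from all the others. Nahm's conjecture proposes an arithmetic condition for one class of series; Calegari, Garoufalidis and Zagier \cite{CGZ} proved that this condition is necessary.

We show that a differential property does this in general. A function is \emph{differentially algebraic} if it satisfies a nontrivial polynomial differential equation with constant coefficients, and \emph{hypertranscendental} otherwise. It does not matter whether the variable is $\tau$ or $q$. Modular forms are differentially algebraic (see \cite{Mah}), whereas the gamma function is not, by H\"older's theorem \cite{Ho}. H\"older's theorem has been extended to large classes of solutions of $q$-difference equations \cite{ADH,HS}. Those results concern the variable $x$ that is shifted to $qx$, with $q$ fixed. They do not apply to the variable $q$. In that variable, the independence results known to us concern particular families, such as $q$-zeta values \cite{Pu,Zu}.

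Call $\zeta q^r$ \emph{special} if $\zeta$ is a root of unity and $r\in\Qz$, and \emph{small} if moreover $r>0$.

\begin{dfn}\label{def:E}
A \emph{$q$-hypergeometric series} is a sum
\begin{equation}\label{eq:series}
\sum_{n\in\Nz^k}q^{Q(n)}\,y_1^{n_1}\cdots y_k^{n_k}\prod_{j}(b_j)_{\ell_j(n)}^{\pm1}
\end{equation}
with finitely many factors and no vanishing denominator. Here $y_i$ and $b_j$ are special, the $\ell_j$ are linear forms with coefficients in $\Nz$, and $Q$ is a rational quadratic form satisfying one of the following conditions:
\begin{itemize}
\item[(i)] $Q>0$ on $\Rz_{\ge0}^k\setminus\{0\}$;
\item[(ii)] $Q$ has nonnegative coefficients, and $y_i$ is small whenever $n_i^2$ does not occur in $Q$.
\end{itemize}
Let $\cE$ be the differential algebra generated by these series, the fields $F_N$, and $(b)_\infty^{\pm1}$ for special $b$ with $(b)_\infty\neq0$.
\end{dfn}

Nahm sums of any rank are of type (i). Other bases are included through identities such as $(b;q^2)_n=(b^{1/2})_n(-b^{1/2})_n$. Splitting the bilateral sum in two shows that $\mu(u,v;\alpha)\in\cE$ for $\alpha\in\Qz$ and $u,v\in\Qz+\Qz\tau$, wherever it is defined.

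\begin{dfn}\label{def:W}
A \emph{modular space} is a finite-dimensional complex vector space of holomorphic functions on $\Hz$ that is stable under $h\mapsto h\circ\gamma$ for all $\gamma\in\SL_2(\Zz)$, and whose members grow at most exponentially as $\Im\tau\to\infty$ in vertical strips. Let $\cW$ be the algebra generated by all modular spaces, the powers $\eta^\kappa$ $(\kappa\in\Cz)$, and $\log\eta$. Its elements are \emph{modular in the wide sense}.
\end{dfn}

Modular spaces are the spans of the logarithmic vector-valued modular forms of weight $0$ of Knopp and Mason \cite{KM}, and the powers of $\eta$ supply the other weights. The algebra $\cW$ contains all weakly holomorphic modular and quasimodular forms on subgroups of finite index. It also contains $\tau$, because $\eta^2$ and $\tau\eta^2$ span a modular space.

Our main result is the following.

\begin{thm}\label{thm:main}
For $f\in\cE$, the following are equivalent.
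\begin{enumerate}
\item $f$ is differentially algebraic.
\item $f$ satisfies a nontrivial polynomial differential equation whose coefficients are functions of $\tau$ meromorphic near some real point.
\item $f$ satisfies a nontrivial linear differential equation with coefficients in $\Cz[q,E_2,E_4,E_6]$.
\item There are $N\ge1$, $R_i\in F_N$, $c_i\in\Cz$ and $h_i\in\cW$ with $h_i(\tau+1)=\e(c_i)h_i(\tau)$, such that
\[
f=\sum_{i=1}^r R_i\,q^{-c_i}h_i .
\]
\end{enumerate}
\end{thm}

Since $\cE$ is a differential algebra, the theorem also applies to every polynomial in $q$-hypergeometric series and their derivatives. The coefficients $R_i$ cannot be omitted: $\sum_n q^{n^2+2n}/(q)_n$ is a combination of the two Rogers--Ramanujan series with coefficients $\pm q^{-1}$.

The proof passes through a weak form of modularity which holds on all of $\cE$. Let $\Sigma$ be the half-plane $\Re\tau>0$. Let $K$ be the field of meromorphic functions on $\Sigma$ that are, on some half-plane $\Re\tau>R$, quotients of holomorphic functions of size $O(e^{C|\tau|})$. Put
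\[
T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
L=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
The monoid $\Gamma^+$ generated by $T$ and $L$ maps $\Sigma$ into itself. We write $\gamma^*f:=f\circ\gamma$.

\begin{dfn}
A finite-dimensional $K$-vector space $V$ of meromorphic functions on $\Sigma\cap\Hz$ is \emph{quantum modular} if its members are $K$-linear combinations of $q$-series and $\gamma^*V$ spans $V$ for every $\gamma\in\Gamma^+$.
\end{dfn}

The point is that the coefficients of the transformation laws continue across the positive real axis, although the $q$-series in general do not. Theorem~\ref{thm:main} is the conjunction of the next two statements.

\begin{thm}\label{thm:qm}
Every $f\in\cE$ belongs to a quantum modular space.
\end{thm}

\begin{thm}\label{thm:holder}
Conditions $(1)$--$(4)$ of Theorem~$\ref{thm:main}$ are equivalent for every $q$-series $f$ that belongs to a quantum modular space.
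\end{thm}

Transformation laws of the kind in Theorem~\ref{thm:qm} were found by Garoufalidis and Zagier \cite{GZ1}, following the factorization of state integrals by Garoufalidis and Kashaev \cite{GK}. Garoufalidis and Wheeler \cite{GW} stated the expectation that they hold for all proper $q$-hypergeometric modules, and proved them for the generalized $q$-hypergeometric equation and several others. Families of single sums are treated in \cite{GRW,Wh}. We need the law for multiple sums, at degenerate parameters and with a growth bound, so we prove it in that form. The argument is a many-variable version of the use of Mordell's integral in \cite{Zw}.

The main new step is Theorem~\ref{thm:holder}. Near a real quadratic point, the transformation law is a regular singular difference equation. A logarithm of its shift operator preserves all differential relations among the series. The idea of passing from a discrete map to a vector field in its Zariski closure comes from the Galois theory of difference equations \cite{HS} and from Malgrange's groupoid \cite{Mal}. The arithmetic of the cocycle at the same quadratic points is studied in \cite{GRW}.

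Theorem~\ref{thm:main} gives a test in the spirit of Ramanujan's letter.

\begin{cor}\label{cor:radial}
Let $f\in\cE$ and $x\in\Qz$. Suppose that, as $t\to+0$,
\begin{equation}\label{eq:radial}
f(x+\ii t)\sim e^{\lambda/t}\,t^{\kappa}\sum_{j=0}^{J}(\log t)^j\sum_{n\ge0}a_{j,n}t^n .
\end{equation}
If one of the series $\sum_n a_{j,n}t^n$ has radius of convergence $0$, then $f$ is hypertranscendental.
\end{cor}

Nahm sums have such expansions at $q=1$ \cite{GZ2,Za}. A Nahm sum is therefore hypertranscendental as soon as its perturbative series diverges. For Lambert series the test gives a complete answer.

\begin{cor}\label{cor:lambert}
Let $k\ge1$ be an integer and let $a\colon\Zz\to\Cz$ be periodic. Then
\[
\sum_{n\ge1}a(n)\,n^{k-1}\frac{q^n}{1-q^n}
\]
is differentially algebraic if and only if $a(-n)=(-1)^ka(n)$ for all $n$. In particular, $\prod_{n\ge1}(1-q^n)^{a(n)}$ is differentially algebraic if and only if $a$ is even. The odd $q$-zeta values and MacMahon's function $\prod_{n\ge1}(1-q^n)^{-n}$ are hypertranscendental.
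\end{cor}

Section~\ref{sec:2} contains the preliminaries and the proof of Theorem~\ref{thm:qm}. Section~\ref{sec:3} proves Theorems~\ref{thm:holder} and~\ref{thm:main}. The corollaries are proved in Section~\ref{sec:4}, and Section~\ref{sec:5} lists what remains open.

\section{Integral representations and transformation formulas of $q$-hypergeometric series}\label{sec:2}

\subsection{The field of coefficients}
The field $K$ is stable under $\partial$, by Cauchy's estimate. It contains $q^\lambda$, $\log(c\tau+d)$ and $(c\tau+d)^\kappa$ for $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma^+$. It also contains every function that is meromorphic on $\Sigma$ and at $\infty$. Since $L\infty=1\in\Sigma$, it follows that $K$ is stable under $\Gamma^+$, and that $R\circ S\in K$ for $R\in F_N$. For $x>0$ we write $K_x$ for the field of germs of meromorphic functions at $x$.

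\begin{lem}\label{lem:periodic}\quad
\begin{enumerate}
\item An element of $K$ with period $N$ lies in $F_N$.
\item Elements of $\cP_N$ that are linearly independent over $F_N$ are linearly independent over $K$.
\item A finite-dimensional complex subspace of $K$ that is stable under $\tau\mapsto\tau+N$ consists of finite sums of terms $\tau^jq^\lambda R$ with $R\in F_N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $g=A/B$ have period $N$, with $A$ and $B$ of exponential type on $\Re\tau>R$. Then $g$ is a meromorphic function of $q^{1/N}\in\Cz^\times$. Suppose that it is not rational. By Picard's theorem it takes some value $c$ infinitely often. So $A-cB$ vanishes on infinitely many distinct progressions $\tau_k+N\Zz$, as far as they lie in the half-plane. Divide it by $\prod_{k\le k_0}\sin(\pi(\tau-\tau_k)/N)$. The quotient has exponential type on $\Re\tau\ge R+1$. For large $k_0$ it decays exponentially on the boundary line, so it is zero by Carlson's theorem \cite[\S5.8]{Ti}. Thus $g=c$, a contradiction.

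(2) In a shortest relation with one coefficient equal to $1$, all coefficients have period $N$. Apply (1).

(3) A basis $g$ satisfies $g(\tau+N)=e^{NC}g(\tau)$ for a constant matrix $C$. Apply (1) to $e^{-\tau C}g$.
\end{proof}

\begin{lem}\label{lem:qm}
Let $V$ and $V'$ be quantum modular.
\begin{enumerate}
\item Each $\gamma^*$, $\gamma\in\Gamma^+$, preserves linear independence over $K$ in $V$. Hence every $\Gamma^+$-stable subspace of $V$ is quantum modular.
\item The spaces $V+V'$ and $V+\partial V$, and the span of $VV'$, are quantum modular.
\item If $x>0$ is irrational, then $K$-independent elements of $V$ are independent over $K_x$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of a basis under $\gamma^*$ spans $V$, which gives (1). Part (2) follows from the definition and the chain rule. For (3), the continued fraction of $x$ gives elements $\gamma\in\Gamma^+$ for which the discs $\gamma\Sigma$ shrink to $x$. If the disc is small enough, $\gamma^*$ turns a given relation over $K_x$ into a relation over $K$. Apply (1).
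\end{proof}

\subsection{Constant terms}

\begin{lem}\label{lem:ct}
Every series \eqref{eq:series} is a linear combination, over some $F_N$, of integrals
\begin{equation}\label{eq:ct}
I=\int_{[0,1]^n}\prod_{j=1}^m\big(a_j\e(\ell_j\cdot z)\big)_\infty^{\varepsilon_j}\,dz ,
\end{equation}
where $\ell_j\in\Zz^n$, $\varepsilon_j=\pm1$, each $a_j$ is special, and $a_j$ is small if $\varepsilon_j=-1$.
\end{lem}

\begin{proof}
In case (i), subdivide the orthant into unimodular simplicial cones so small that the bilinear form of $Q$ is positive on each of them. The lattice points in the relative interior of a cone form a translate of a free monoid. Using $(b)_{l+l'}=(b)_l(bq^l)_{l'}$, we are reduced to case (ii).

In case (ii), split the $n_i$ into residue classes so that $Q$ has integer coefficients. Then separate the terms in which some $n_i$ is less than a large constant. They form finitely many series in fewer variables, to which induction applies. After shifting the remaining indices, we may assume that all $y_i$ and all $b_j$ with $\ell_j\ne0$ are small.

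Write $(b)_l=(b)_\infty/(bq^l)_\infty$ and use Euler's expansions
\[
\frac1{(bq^l)_\infty}=\sum_{k\ge0}\frac{b^kq^{kl}}{(q)_k},\qquad
(bq^l)_\infty=\sum_{k\ge0}\frac{(-b)^kq^{\binom k2+kl}}{(q)_k}.
\]
Apart from factors $(b_j)_\infty^{\pm1}$, we obtain a sum $\sum_{n}\prod_iy_i^{n_i}\prod_\nu c_\nu(n)$ over an orthant, with small $y_i$. Each $c_\nu$ has one of the forms
\[
q^{\binom{n_i}2}/(q)_{n_i},\qquad 1/(q)_{n_i},\qquad q^{n_in_{i'}},
\]
where $i=i'$ is allowed. Let $0<\delta<1$ be rational. After multiplication by $q^{\delta n_i}$, or by $q^{\delta(n_i+n_{i'})}$ in the last case, these are the Fourier coefficients at nonnegative indices of
\[
(-q^\delta x)_\infty,\qquad 1/(q^\delta x)_\infty,\qquad \mathsf k(q^\delta x,q^\delta x')
\]
on $|x|=|x'|=1$. Here $\mathsf k$ is Kronecker's function \cite[\S5.2]{GR},
\[
\mathsf k(x,y)=\sum_{n\in\Zz}\frac{y^n}{1-xq^n}
=\frac{(q)_\infty^2(xy)_\infty(q/xy)_\infty}{(x)_\infty(q/x)_\infty(y)_\infty(q/y)_\infty}.
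\]
Multiply these functions together, using separate variables for each $\nu$. Multiply also by $\prod_i(1-y_i'/X_i)^{-1}$, where $X_i$ is the product of the variables attached to $n_i$, and $y_i'$ is $y_i$ divided by one factor $q^\delta$ for each such variable. For small $\delta$, the $y_i'$ are small, and the constant term of the product is our sum. Finally, $(1-x)^{-1}=(qx)_\infty/(x)_\infty$.
\end{proof}

\subsection{The transformation formula for generic parameters}
Fix the $\ell_j$ and $\varepsilon_j$ in \eqref{eq:ct}, and let $a_j=\e(\alpha_j)$ be variables. Put $x_i=\e(z_i)$, $w_j=\ell_j\cdot z+\alpha_j$, $\kk=\Qz(a_1,\dots,a_m,q)$, and
\[
P_l:=\prod_j\big(q^{\varepsilon_jl}\e(w_j)\big)_\infty^{\varepsilon_j},\qquad
M:=\bigcup_{l\ge0}\kk\big[x_1^{\pm1},\dots,x_n^{\pm1}\big]P_l .
\]
Let $\sigma_i$ be the shift $z_i\mapsto z_i+\tau$. There is a constant $c$ such that $P_l$ and $\sigma_i^{\pm1}P_l$ are Laurent polynomial multiples of $P_{l+c}$, of degree in $x$ bounded independently of $l$. So for large $c'$ the spaces $M_s:=\operatorname{span}\{x^kP_{cs}:|k|\le c's\}$ form an increasing exhaustive filtration of $M$. Moreover $\dim M_s=O(s^n)$, and $x_i^{\pm1}$ and $\sigma_i^{\pm1}$ map $M_s$ into $M_{s+1}$. A module over the quantum torus with such a filtration is holonomic, and the coinvariants of a holonomic module have finite dimension \cite{GL,Sab}. Hence
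\[
H:=M\Big/\sum_i(\sigma_i-1)M
\]
has finite dimension $D$ over $\kk$. Choose a basis $\phi_1,\dots,\phi_D$ of the form $x^kP_{k_0}$, and put
\[
J(\alpha,\tau):=\bigg(\int_{[0,1]^n}\phi_i\,dz\bigg)_{1\le i\le D}\qquad(\Im\alpha_j\gg0).
\]
By Cauchy's theorem, the integral of a given element of $\sum_i(\sigma_i-1)M$ vanishes for $\Im\alpha_j\gg0$. The shifts $\alpha\mapsto\alpha+k\tau$, $k\in\Zz^m$, act semilinearly and bijectively on $H$. Therefore
\begin{equation}\label{eq:contig}
J(\alpha+k\tau,\tau)=A_kJ(\alpha,\tau),\qquad A_k\in\GL_D(\kk).
\end{equation}
This continues $J$ meromorphically to $\Cz^m\times\Hz$. The integral of $x^kP_l$ is a $\kk$-linear combination of the entries of $J$ throughout the domain where $\Im\alpha_j>l\Im\tau$ for all $j$ with $\varepsilon_j=-1$.

For a function $\phi(z,\alpha,\tau)$, write $\tilde\phi:=\phi(z/\tau,\alpha/\tau,-1/\tau)$; in particular $\tilde q=\e(-1/\tau)$. We compare $P_l$ and $\tilde P_k$ by means of Faddeev's quantum dilogarithm
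\[
\Phi(w):=\frac{(\e(w);q)_\infty}{(\tilde q\,\e(w/\tau);\tilde q)_\infty},\qquad
\Phi(w)=(1-\e(w))\Phi(w+\tau).
\]
Directly from the definitions,
\begin{equation}\label{eq:ratio}
\tilde P_k/P_l=\prod_j\Phi\big(w_j+1-\varepsilon_j(k-l\tau)\big)^{-\varepsilon_j}.
\end{equation}

For $\tau\in\Sigma$ put $b=\sqrt\tau$ and $p(w):=\Re(w/b)/\Re b$. The map $p$ is $\Rz$-linear, $p(\tau)=1$ and $p(1)=1/|\tau|$. Its kernel $\ii b\Rz$ makes an angle less than $\pi/4$ with the imaginary axis. The function $\Phi$ continues meromorphically to $\Cz\times\Sigma$, and
\begin{equation}\label{eq:faddeev}
\log\Phi(w)=\int_{\Rz+\ii0}\frac{e^{wy/b}}{(e^{by}-1)(e^{y/b}-1)}\frac{dy}y\qquad\big(0<p(w)<1+p(1)\big);
\end{equation}
see \cite{Fa,Na}.

Fix $0<\tau_0<1$ and let $\Re\tau>\tau_0$. A holomorphic function of $\tau$ and other variables is \emph{tame} on a domain if it is bounded there by $e^{C\Lambda}$ for some constant $C$, where $\Lambda$ is the sum of the absolute values of all the variables.

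\begin{lem}\label{lem:phi}
For every $\rho>0$, the function $1/\Phi$ is tame on $p(1)<p(w)<\rho$, and $\Phi$ is tame on $-\rho<p(w)<1$.
\end{lem}

\begin{proof}
By the functional equation, it suffices to show that $\log|\Phi(w)|=O(|\tau|+|w|)$ for $0\le p(w)-\frac12p(1)\le1$. For real $y$ with $|y|\ge\tau_0/|b|$ we have
\[
|e^{y/b}-1|\ge|y|\Re(b^{-1})\,e^{y\Re(b^{-1})/2},\qquad
|e^{by}-1|\ge c\max\big(1,e^{y\Re b}\big)
\]
with a constant $c>0$. So the integrand of \eqref{eq:faddeev} is $O(|b|/|y|^2)$ there. The same bound holds on the upper half of the circle $|y|=\tau_0/|b|$ if $\Im(w/b)\ge0$, and on the lower half otherwise. The integral along the resulting contour is $O(|\tau|)$. In the second case we also pick up a residue term $-\pi\ii w^2/\tau+O(|\tau|+|w|)$. Its real part is $O(|\tau|+|w|)$, because $\Re(w/b)=O(|b|)$.
\end{proof}

\begin{lem}\label{lem:solve}
Let $\rho>2/\tau_0$, and let $\Psi$ be tame on the strip $|p(z_i)|<\rho$ $(1\le i\le n)$. It may also depend on $\alpha$.
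\begin{enumerate}
\item For each $i$ there is a tame $G$ with $G|_{z_i\mapsto z_i+1}-G=\Psi$. It has period $1$ in every other $z_{i'}$ in which $\Psi$ does.
\item If $\Psi$ has period $1$ in every $z_i$, then it is a Laurent polynomial in $x$ with tame coefficients.
\item For fixed $\tau$, the same statements hold for the period $\tau$, with $\e(z_i/\tau)$ in place of $x_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $z$ for $z_i$. For $z$ between the lines $\ii b\Rz$ and $1+\ii b\Rz$, put
\[
G(z):=\int_{\ii b\Rz}\bigg(\frac{\cos\pi z}{\cos\pi y}\bigg)^{2k}\frac{\Psi(y)\,dy}{\e(y-z)-1}.
\]
On the lines $s+\ii b\Rz$ with $|s|\le1/4$ we have $|\cos\pi y|\ge ce^{\pi|y|/\sqrt2}$. So the integral converges if $k$ is large compared with the growth constant of $\Psi$. It is holomorphic in all variables, as one sees by parametrizing the line. Moving the line across $z$ continues $G$ and gives $G(z+1)-G(z)=\Psi(z)$. The lines with $s=\pm1/4$ give a tame bound for $0\le p(z)\le p(1)$. Every point of the strip is reached from there by $O(|\tau|)$ uses of the difference equation, and this preserves tameness.

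(2) The function $\Psi$ is entire in $z$. On $0\le p(z_i)\le p(1)$ we have $|z_i|\le\sqrt2\,|\Im z_i|+1$. Hence $\Psi$ is a Laurent polynomial whose degree is bounded in terms of the growth constant alone. Its coefficients are integrals over $[0,1]^n$, so they are tame.

(3) Repeat the proof in the variable $z/\tau$. This replaces $b$ by $1/b$.
\end{proof}

\begin{prop}\label{prop:generic}
There is a meromorphic matrix $\Omega$ on $\Cz^m\times\Sigma$ with $\det\Omega\not\equiv0$ and
\begin{equation}\label{eq:generic}
J(\alpha/\tau,-1/\tau)=\Omega(\alpha,\tau)J(\alpha,\tau)\qquad(\tau\in\Sigma\cap\Hz).
\end{equation}
On each domain $\mathcal D=\{\Re\tau>\tau_0,\ |p(\alpha_j)|<\rho\}$, its entries are $\kk$-linear combinations of tame functions.
\end{prop}

\begin{proof}
\emph{Step $1$: a double complex.} Let $\cG$ be the union over $l$ of the spaces of products $\Psi P_l$, with $\Psi$ tame on a strip $|p(z_i)|<\rho$. We use $\cG$ in two ways. Either $(\alpha,\tau)$ is a fixed point with $\tau\in\Hz$, or $(\alpha,\tau)$ ranges over $\mathcal D$ and the $P_l$ are symbols subject to their shift relations. Each shift in $z$ loses a bounded amount of width. We start with $\rho$ large enough for the boundedly many steps below, and pass to narrower strips without comment.

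A cochain is a polynomial in anticommuting variables $\theta_1,\dots,\theta_n,\psi_1,\dots,\psi_n$ with coefficients in $\cG$. Let $\sigma_i'$ be the shift $z_i\mapsto z_i+1$, and put
\[
\delta_1=\sum_i\theta_i(\sigma_i'-1),\qquad
\delta_\tau=\sum_i\psi_i(\sigma_i-1),\qquad
\delta=\delta_1+\delta_\tau .
\]
Then $\delta^2=0$. Call a cochain \emph{reduced} if it contains no $\theta_i$ and its coefficients are Laurent polynomials in $x$ times some $P_l$.

The $P_l$ are fixed by $\sigma_i'$. By Lemma~\ref{lem:solve}(1), a $\delta_1$-closed cochain of positive $\theta$-degree is therefore $\delta_1$-exact: one removes $\theta_n,\theta_{n-1},\dots$ in turn, as in the Poincar\'e lemma. Now suppose that $\delta\beta$ contains no $\theta_i$. Then the part of $\beta$ of highest $\theta$-degree is $\delta_1$-closed. If this degree is positive, we lower it by subtracting a $\delta$-coboundary. If it is zero, $\beta$ is reduced by Lemma~\ref{lem:solve}(2). We have proved:
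\begin{equation}\label{eq:star}
\text{if $\delta\beta$ contains no $\theta_i$, then $\beta$ is a reduced cochain plus a coboundary.}
\end{equation}

By \eqref{eq:ratio} and Lemma~\ref{lem:phi}, the ratio $\tilde P_k/P_l$ is tame when $l$ is large. So $\tilde\phi_i\in\cG$. It is fixed by all the shifts $\sigma_1,\dots,\sigma_n$, so $\tilde\phi_i\theta_1\cdots\theta_n$ is closed. By \eqref{eq:star},
\begin{equation}\label{eq:zigzag}
\tilde\phi_i\,\theta_1\cdots\theta_n=\chi_i\,\psi_1\cdots\psi_n+\delta\beta_i ,
\end{equation}
where $\chi_i$ is a Laurent polynomial times some $P_l$.

\emph{Step $2$: invertibility.} Call $(\alpha,\tau)$, with $\tau\in\Sigma\cap\Hz$, \emph{very general} if each of the tuples $(a,q)$ and $(\tilde a,\tilde q)$ is algebraically independent over $\Qz$. Such points are dense. At such a point, $M$ and its image $\tilde M$ specialize to complex vector spaces. Their coinvariants under the $\sigma_i$ and the $\sigma_i'$, respectively, have bases $(\phi_i)$ and $(\tilde\phi_i)$.

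By \eqref{eq:star}, $\chi\,\psi_1\cdots\psi_n$ is a coboundary exactly when $\chi$ vanishes in the coinvariants. At a fixed point, $P_l/\tilde P_k$ is tame for large $k$, again by Lemma~\ref{lem:phi}. Thus $\cG$ is also the union of the spaces of products $\Psi\tilde P_k$. By Lemma~\ref{lem:solve}(3), statement \eqref{eq:star} holds with the two periods exchanged. So $\tilde\phi\,\theta_1\cdots\theta_n$ is a coboundary exactly when $\tilde\phi$ vanishes in the coinvariants. Consequently, the classes of $\chi_1,\dots,\chi_D$ do not depend on any choices, and they are linearly independent. Define an invertible matrix $\Omega$ by
\[
\chi_i\equiv(-\tau)^n\sum_{i'}\Omega_{ii'}\phi_{i'} .
\]

\emph{Step $3$: dependence on the parameters.} Carry out Step 1 over $\mathcal D$. Then $\chi_i$ is a finite sum of terms $x^kP_l$ with tame coefficients. Expressing each $x^kP_l$ in the basis of $H$, we obtain a matrix on $\mathcal D$ whose entries are $\kk$-linear combinations of tame functions. It agrees with $\Omega$ at very general points. The matrices for different $\mathcal D$ therefore glue to a meromorphic matrix on $\Cz^m\times\Sigma$ with nonzero determinant.

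\emph{Step $4$: the integrals.} Fix $\tau\in\Sigma\cap\Hz$. Take $\alpha_j=s$ if $\varepsilon_j=1$, and $\alpha_j=t\tau-s$ if $\varepsilon_j=-1$, with $t$ large and then $s$ much larger. The conditions below are open, so we may move to a nearby very general point.

By \eqref{eq:ratio} and Lemma~\ref{lem:phi}, $\tilde P_{k_0}/P_0$ is tame on the strip. So Step 1 can start from $l=0$. It then involves only $P_l$ with $l\le l_0$, where $l_0$ does not depend on $s$ or $t$. Since $t$ is large, all coefficients in \eqref{eq:zigzag} are holomorphic near the product of parallelograms $([0,1]+[0,1]\tau)^n$.

Define a linear functional on cochains of degree $n$ with such coefficients. A term $g\,\omega_1\cdots\omega_n$ with $\omega_i\in\{\theta_i,\psi_i\}$ goes to $\int_{C_1\times\dots\times C_n}g\,dz$. Here $C_i$ runs from $0$ to $\tau$ if $\omega_i=\theta_i$, and from $1$ to $0$ if $\omega_i=\psi_i$. All other monomials go to zero. This functional vanishes on coboundaries, since in each variable
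\[
\int_0^\tau\big(g(z+1)-g(z)\big)\,dz-\int_0^1\big(g(z+\tau)-g(z)\big)\,dz=0
\]
by Cauchy's theorem. Applying it to \eqref{eq:zigzag} gives
\[
\int_{[0,\tau]^n}\tilde\phi_i\,dz=(-1)^n\int_{[0,1]^n}\chi_i\,dz .
\]
For $\varepsilon_j=-1$, the number $\Im(\alpha_j/\tau)$ is large because $s$ is. So the left side is $\tau^nJ_i(\alpha/\tau,-1/\tau)$. This proves \eqref{eq:generic} on a dense subset of an open set, and hence everywhere.
\end{proof}

\subsection{Specialization}
The matrix $\Omega$ may be singular at special parameters. We deal with this by expanding along a line.

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
For small $b$, the product $(b)_\infty^{\pm1}$ is an integral \eqref{eq:ct} with $n=0$. By Lemmas~\ref{lem:qm}(2) and~\ref{lem:ct}, it therefore suffices to treat one integral $I$. Choose $N$ such that its parameters $\alpha_j$ lie in $N^{-1}(\Zz\tau+\Zz)$. For $\br,\bs\in N^{-1}\Zz^m$, put
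\[
J_{\br,\bs}(t,\tau):=J(\br\tau+\bs+tv,\tau),
\]
and expand it as a Laurent series in $t$. We choose $v\in\Cz^m$ outside a countable union of proper analytic sets. Then $J$, $A_k^{\pm1}$, $\Omega^{\pm1}$ and all elements of $\kk$ have well-defined restrictions to these surfaces.

If the entries of $\br$ are large, the coefficients of $J_{\br,\bs}$ are holomorphic in $|q^{1/N}|<1$. By \eqref{eq:contig}, they always lie in $\cP_N$, and the entries of all the $J_{\br,\bs}$ span a finite-dimensional space $W\subset\cP_N((t))$ over $F_N((t))$. Since $F_N((t))$ is complete, $W\cap\cP_N[[t]]$ is a lattice over $F_N[[t]]$. Let $U$ be a column vector whose entries form a basis of this lattice, and let $u:=U|_{t=0}$. The entries of $u$ are independent over $F_N$, hence over $K$ by Lemma~\ref{lem:periodic}(2). Their span over $F_N$ contains $I$, because the integral of $P_0$ is holomorphic near the given parameters.

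Let $\SL_2(\Zz)$ act by $\gamma(t,\tau)=(t/(c\tau+d),\gamma\tau)$. We have $J_{\br,\bs}\circ T=J_{\br,\br+\bs}$, and $T^N$ acts trivially on $W$. So $U\circ T=AU$ with $A$ invertible over $F_N[[t]]$. By \eqref{eq:generic},
\[
J_{\br,\bs}\circ S=\Omega(\bs\tau-\br+tv,\tau)\,J_{\bs,-\br}.
\]
For $|t|\le1$ and $\Re\tau>1$, the argument of $\Omega$ stays in a fixed domain $\mathcal D$. By Proposition~\ref{prop:generic} and Cauchy's estimate, this matrix is invertible over $K((t))$. Hence $U\circ S=BU$ with $B$ invertible over $K((t))$. The entries of $B$ lie in $K[[t]]$, because $U\circ S$ has no pole at $t=0$ and the entries of $u$ are independent over $K$.

Let $\nu\ge0$ be the order of $\det B$ at $t=0$. Since $L=TST$, we have $U\circ L=B'U$, where $B'$ has entries in $K[[t]]$ and $\det B'$ has order $\nu$. Now compute $U\circ S$ again from the identity $S=TSL$. The matrix $B$ is unique, so $\nu=2\nu$. Thus $\nu=0$. Setting $t=0$, we find that $u\circ T$ and $u\circ L$ are obtained from $u$ by invertible matrices over $K$. The span of $u$ over $K$ is the required space.
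\end{proof}

\section{Proofs of the main results}\label{sec:3}

Let $V\neq0$ be a quantum modular space of dimension $r$. Let $A$ be the $K$-algebra generated by $V$ and all its derivatives. By Lemma~\ref{lem:qm}, $A$ is an increasing union of quantum modular spaces. So each $\gamma^*$ takes a $K$-basis of $A$ to a $K$-basis. We identify $\mathfrak{sl}_2$ with the vector fields $\xi\partial$, where $\xi\in\Cz[\tau]$ has degree at most $2$.

\begin{dfn}
A \emph{symmetry} of $V$ is a derivation $X=\xi\partial+X^\circ$ of $A$ with $XV\subset V$, where $\xi\partial\in\mathfrak{sl}_2$ and $X^\circ$ is a $K$-linear derivation that commutes with $\partial$. The symmetries form a complex Lie algebra $\fg$, and $X\mapsto\xi\partial$ is a homomorphism $\fg\to\mathfrak{sl}_2$.
\end{dfn}

For $\gamma\in\Gamma^+$ and $X\in\fg$, there is a unique $X^\gamma\in\fg$ with
\begin{equation}\label{eq:conj}
X^\gamma\gamma^*=\gamma^*X .
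\end{equation}
Its vector field is $(c\tau+d)^2\xi(\gamma\tau)\partial$. Its $K$-linear part is the $K$-linear extension of $\gamma^*a\mapsto\gamma^*(X^\circ a)$. This part commutes with $(c\tau+d)^2\partial$, and therefore with $\partial$. The map $X\mapsto X^\gamma$ is linear and injective.

\begin{prop}\label{prop:onto}
The homomorphism $\fg\to\mathfrak{sl}_2$ is surjective.
\end{prop}

\begin{proof}
By \eqref{eq:conj} the image is stable under $T$ and $L$. The adjoint representation is irreducible, so it suffices to find one symmetry with $\xi\ne0$.

\emph{A good fixed point.} Let $u$ be a basis of $V$, and write $\gamma^*u=\Omega_\gamma u$. The points of $(0,\infty)$ where $\Omega_T$ or $\Omega_L$ is not holomorphic and invertible form a discrete set $Z$. Consider the hyperbolic elements $\gamma=(TL)^kT^2L$, $k\ge1$. The attracting fixed points of the cyclic rotations of this word lie in $[1/3,3]$. They are different for different $k$, as their continued fractions show. Choose $k$ so that none of them lies in $Z$. By the cocycle relation, $\Omega_\gamma$ is holomorphic and invertible at the attracting fixed point $x>0$ of $\gamma$.

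Let $x'<0$ be the other fixed point, and put $t=(\tau-x)/(\tau-x')$. Then $t\circ\gamma=\lambda t$ with $0<\lambda<1$. The vector field $\vartheta:=t\,d/dt$ equals $\xi_0\partial$ with $\xi_0=(\tau-x)(\tau-x')/(x-x')$, and it commutes with $\gamma^*$.

\emph{A local grading.} Let $V_x=K_xV$ and $A_x=K_xA$. By Lemma~\ref{lem:qm}(3), $A_x=K_x\otimes_KA$. A system $u(\lambda t)=\Omega_\gamma(t)u(t)$ whose matrix is holomorphic and invertible at $t=0$ is equivalent, over the convergent Laurent series, to a system with constant matrix \cite[\S1.1]{Sau}. So $V_x$ has a basis consisting of generalized eigenvectors of $\gamma^*$.

Let $B_c\subset A_x$ be the generalized eigenspace of $\gamma^*$ for $c\in\Cz^\times$. Then $B_cB_{c'}\subset B_{cc'}$, $\vartheta B_c\subset B_c$ and $B_{\lambda c}=tB_c$. Hence $A_x$ is spanned over $K_x$ by $B:=\bigoplus_{\lambda<|c|\le1}B_c$. We claim that
\begin{equation}\label{eq:tensor}
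A_x=K_x\otimes_\Cz B .
\end{equation}
Let $\beta$ be a $\Cz$-basis of a finite-dimensional $\gamma^*$-stable subspace of $B$, with $\gamma^*\beta=C\beta$. Let $\mathcal R$ be the space of row vectors $\phi$ over $K_x$ with $\phi\beta=0$, and let $\hat{\mathcal R}=\Cz((t))\otimes_{K_x}\mathcal R$. The space $\hat{\mathcal R}$ is $t$-adically closed and stable under $\phi(t)\mapsto\phi(\lambda t)C$. This operator acts on the coefficient of $t^j$ by $\lambda^jC$, and these matrices have pairwise disjoint spectra. Applying polynomials in the operator and passing to the limit, we see that $\hat{\mathcal R}$ contains the leading coefficient of each of its elements. A constant vector in $\hat{\mathcal R}$ lies in $\mathcal R$, and so it is zero. Thus $\mathcal R=0$, which proves \eqref{eq:tensor}.

\emph{The symmetry.} Put $\chi(c):=\log|c|/\log\lambda$. By \eqref{eq:tensor}, we can define $X$ on $A_x$ by
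\[
X(\phi\beta):=\big(\vartheta\phi+\chi(c)\phi\big)\beta\qquad(\phi\in K_x,\ \beta\in B_c,\ \lambda<|c|\le1).
\]
Since $\chi(\lambda)=1$, the same formula holds for every $c$. Since $\chi(cc')=\chi(c)+\chi(c')$, the map $X$ is a derivation. It preserves $V_x$, and it commutes with $\gamma^*$ and $\vartheta$. So $X-\vartheta$ is $K_x$-linear and commutes with $\partial$.

Write $Xu=Yu$, with $Y$ a matrix over $K_x$. As $X$ commutes with the powers of $\gamma^*$,
\[
Y=\Omega_{\gamma^n}^{-1}\big((Y\circ\gamma^n)\,\Omega_{\gamma^n}-\vartheta\Omega_{\gamma^n}\big).
\]
For large $n$, the disc $\gamma^n\Sigma$ is so close to $x$ that $Y\circ\gamma^n$ has entries in $K$. Hence $Y$ has entries in $K$. So $X$ preserves $V$ and $A$, and it is a symmetry with $\xi=\xi_0$.
\end{proof}

\begin{prop}\label{prop:finite}
If $\fg$ has finite dimension, then $V\cap\cW$ spans $V$ over $K$.
\end{prop}

\begin{proof}
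By Proposition~\ref{prop:onto} and Levi's theorem, $\fg$ has a subalgebra $\mathfrak s$ that maps isomorphically onto $\mathfrak{sl}_2$. Let $X_{-1},X_0,X_1\in\mathfrak s$ lift $\partial,\tau\partial,\tau^2\partial$. Then
\[
[X_{-1},X_0]=X_{-1},\qquad[X_0,X_1]=X_1,\qquad[X_{-1},X_1]=2X_0 .
\]
Choose an irrational $x>0$ at which the matrix of $X_{-1}$, in some basis of $V$, is holomorphic. The kernel $V^\flat$ of $X_{-1}$ on $V_x$ is the solution space of a nonsingular linear differential system. So it has dimension $r$ over $\Cz$ and spans $V_x$. It is stable under $X_0$. Fix an eigenvalue $\beta$ of $X_0$ on $V^\flat$, and write $X_0=\beta+\mathsf n$ on its generalized eigenspace $V_\beta^\flat$, with $\mathsf n$ nilpotent. We shall prove that $V_\beta^\flat\subset V\cap\cW$.

\emph{Changing the weight.} Let $s$ be an indeterminate, which will later become $4\log\eta$. Put $\kappa=\beta+m$ with a large $m\in\Nz$, and
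\[
V':=\bigoplus_{j<r}V\,s^je^{\kappa s},\qquad V'_x:=K_x\otimes_KV' .
\]
Let $X\in\fg$ act on these spaces by the Leibniz rule and $Xs=-\xi'$. Let $\gamma^*$ act by $\gamma^*s=s+\lambda_\gamma$, where
\[
\lambda_\gamma:=4\log\eta(\gamma\tau)-4\log\eta(\tau)=2\log(c\tau+d)+\mathrm{const}.
\]
Both $\lambda_\gamma$ and $e^{\kappa\lambda_\gamma}$ lie in $K$. This defines an action of $\fg$, and \eqref{eq:conj} continues to hold. Indeed, with $\xi^\gamma=(c\tau+d)^2\xi(\gamma\tau)$ we have $-(\xi^\gamma)'+\xi^\gamma\lambda_\gamma'=-\xi'\circ\gamma$.

The kernel of $X_{-1}$ on $V_x'$ is $\bigoplus_{j<r}V^\flat s^je^{\kappa s}$. It has finite dimension. The eigenvalues of $X_0$ on it are $\beta'-\beta-m$, where $\beta'$ runs over the eigenvalues on $V^\flat$. For $v\in V_\beta^\flat$, put
\[
w(v):=e^{\kappa s}\sum_{j<r}\frac{s^j}{j!}\,\mathsf n^jv .
\]
Then $X_{-1}w(v)=0$ and $X_0w(v)=-m\,w(v)$. The commutation relations give
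\[
X_{-1}X_1^kw(v)=k(k-1-2m)X_1^{k-1}w(v).
\]
So $X_1^{2m+1}w(v)$ is killed by $X_{-1}$, and $X_0$ acts on it by $m+1$. For large $m$, this is not one of the eigenvalues listed above. Hence $X_1^{2m+1}w(v)=0$, and $w(v)$ generates a finite-dimensional $\mathfrak s$-module.

\emph{The finite vectors.} Let $E_x$ be the sum of all finite-dimensional $\mathfrak s$-submodules of $V_x'$. It is a direct sum of irreducible modules, each of which meets the kernel of $X_{-1}$. So $E_x$ has finite dimension. The space $\fg E_x$ is a finite-dimensional $\mathfrak s$-module, so it lies in $E_x$. Thus $E_x$ is also the sum of all finite-dimensional $\fg$-submodules of $V_x'$.

Let $E\subset E_x$ be the sum of all finite-dimensional $\fg$-submodules of $V'$. The maps $X\mapsto X^\gamma$ are bijective, since $\dim\fg<\infty$. By \eqref{eq:conj}, $E$ is therefore stable under $\Gamma^+$. If $\gamma\Sigma$ is a sufficiently small disc around $x$, then $\gamma^*$ maps $E_x$ into $E$, and it does so injectively by Lemma~\ref{lem:qm}(1). Comparing dimensions, we get $E=E_x$. In particular $w(v)\in V'$, and hence $v\in V$.

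\emph{A modular space.} Substitute $s=4\log\eta$, and let $\bar E$ be the image of $E$. It is a finite-dimensional space of meromorphic functions on $\Sigma\cap\Hz$, on which $T^*$ and $L^*$ act bijectively. By means of $T^*$, its members extend to $\Hz$. The extended space is stable under $\SL_2(\Zz)$, which is generated by $T$ and $L$.

We have $4\log\eta=\pi\ii\tau/3+4\log(q)_\infty$. So the members of $\bar E$ are $K$-linear combinations of $q$-series. They have no poles in $\Hz$ near $x$. Their set of poles is invariant under $\SL_2(\Zz)$, and every orbit in $\Hz$ accumulates at $x$. So they are holomorphic on $\Hz$.

Write them in terms of $K$-independent $q$-series with a common period $N$. The coefficients span a finite-dimensional subspace of $K$ that is stable under $\tau\mapsto\tau+N$. By Lemma~\ref{lem:periodic}(3), they grow at most exponentially as $\Im\tau\to\infty$. Thus $\bar E$ is a modular space. Finally,
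\[
v=e^{-\kappa s}\sum_{j<r}\frac{(-s)^j}{j!}\,w(\mathsf n^jv),
\]
and substituting $s=4\log\eta$ shows that $v\in\cW$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
The implication (1)$\Rightarrow$(2) is trivial.

(2)$\Rightarrow$(4). Let $f\ne0$ have period $N$. After a translation, we may suppose that the coefficients of the equation lie in $K_x$ for an irrational $x>0$. By Lemma~\ref{lem:qm}(2) and (3), $f$ satisfies a nontrivial polynomial differential equation over $K$. So does each $\gamma^*f$.

Let $V$ be the span of the $\gamma^*f$, $\gamma\in\Gamma^+$. It is quantum modular by Lemma~\ref{lem:qm}(1). Its algebra $A$ has finite transcendence degree $e$ over $K$.

The kernel of $\fg\to\mathfrak{sl}_2$ consists of $K$-linear derivations that commute with $\partial$. Such derivations, if independent over $\Cz$, are independent over the fraction field of $A$. Indeed, take a shortest relation $\sum_ia_iX_i=0$ with $a_1=1$. Its commutator with $\partial$ is $\sum_i(\partial a_i)X_i=0$, so the $a_i$ are constant. Hence $\dim\fg\le e+3$, and Proposition~\ref{prop:finite} shows that $U:=V\cap\cW$ spans $V$.

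The space $U$ is a $\Cz[\tau]$-module, and $T^*$ acts on it locally finitely. On the generalized eigenspace for an eigenvalue $\lambda$, the operator $\Delta=\log(T^*/\lambda)$ is locally nilpotent and satisfies $[\Delta,\tau]=1$. By induction on the order of nilpotence, this eigenspace is generated over $\Cz[\tau]$ by $\ker\Delta$. So $V$ has a basis $h_1,\dots,h_r$ in $\cW$ with $h_i(\tau+1)=\e(c_i)h_i(\tau)$.

Write $f=\sum_ig_ih_i$ with $g_i\in K$. By uniqueness of the coefficients, $q^{c_i}g_i$ has period $N$. It lies in $F_N$ by Lemma~\ref{lem:periodic}(1). This proves (4).

(4)$\Rightarrow$(3). The field $\mathcal F=\Cz(q,E_2,E_4,E_6)$ is stable under $\partial$, by Ramanujan's equations. The functions that satisfy a linear differential equation over $\mathcal F$ form a ring. This ring contains $F_N$ and $q^c$. It contains $\eta^\kappa$ and $\log\eta$, because $\partial\log\eta=\pi\ii E_2/12$.

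It remains to treat a modular space. Consider the monic linear equation in $d/dj$ that has this space as its space of solutions, where $j$ is the modular invariant. Its coefficients are quotients of Wronskian minors, and are invariant under $\SL_2(\Zz)$. Each minor is an eigenfunction of $T^*$ of at most exponential growth. So the coefficients are meromorphic at the cusp, and therefore lie in $\Cz(j)$. Since $j\in\mathcal F$, this gives an equation over $\mathcal F$.

(3)$\Rightarrow$(1). The derivatives of $f$ generate a field of finite transcendence degree over $\mathcal F$, and hence over $\Cz$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The elements of $\cE$ are $q$-series. Combine Theorems~\ref{thm:qm} and~\ref{thm:holder}.
\end{proof}

\section{Radial expansions related to differential transcendence}\label{sec:4}

Call a function of small $t>0$ \emph{closed} if, for every $M$, it equals a finite sum of terms
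\[
e^{\lambda/t}\,t^\kappa(\log t)^j\phi(t)\qquad(\lambda,\kappa\in\Cz,\ j\in\Nz,\ \phi\text{ holomorphic at }0)
\]
up to an error $O(e^{-M/t})$. The closed functions form a ring.

\begin{proof}[Proof of Corollary~\ref{cor:radial}]
Suppose that $f$ is differentially algebraic. Choose $\gamma\in\SL_2(\Zz)$ with $\gamma\infty=x$. Then $x+\ii t=\gamma\tau'$ with $\tau'=-d/c+\ii/(c^2t)$.

By the Jordan form of $T^*$, a member of a modular space is a finite sum of terms $\tau^jq^\lambda H(q)$, with $H$ meromorphic at $0$. Together with the transformation law of $\log\eta$, this shows that $h(x+\ii t)$ is closed for every $h\in\cW$. The coefficients $R_iq^{-c_i}$ in Theorem~\ref{thm:main}(4) are meromorphic at $t=0$. Hence $f(x+\ii t)$ is closed.

Asymptotic expansions in the monomials $e^{\lambda/t}t^\kappa(\log t)^j$ are unique. Indeed, the dominant terms of a nonzero difference would give a nontrivial linear combination of functions $e^{\ii\omega/t}t^{\ii\omega'}$, with $\omega,\omega'\in\Rz$, that tends to $0$. This is impossible, since these functions are orthonormal for the logarithmic mean as $t\to0$. So each series $\sum_na_{j,n}t^n$ in \eqref{eq:radial} is the Taylor series of a holomorphic function.
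\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lambert}]
Let $a$ have period $M$, and call the Lambert series $G$. It is a linear combination of the sums
\[
\sum_{n,m\ge0}\binom{n+j}jq^{(Mn+n_0)(m+1)},\qquad1\le n_0\le M,\quad 0\le j<k.
\]
The binomial coefficient counts the ways of writing $n$ as a sum of $j+1$ elements of $\Nz$. So these sums are of type (ii), and $G\in\cE$.

If $a(-n)=(-1)^ka(n)$, then $G$ is, up to an additive constant, an Eisenstein series of weight $k$ on $\Gamma_1(M)$. It is modular, or quasimodular if $k=2$, and so it is differentially algebraic.

Suppose that this symmetry fails. Put $L(a,s)=\sum_{n\ge1}a(n)n^{-s}$. The Mellin transform of $G$ at $q=e^{-t}$ is $\Gamma(s)\zeta(s)L(a,s-k+1)$. Apart from finitely many singular terms, the expansion of $G$ is therefore
\[
\sum_{n\ge0}\frac{(-t)^n}{n!}\,\zeta(-n)\,L(a,1-k-n).
\]
Let $\hat a(m)=\sum_{j\bmod M}a(j)\e(jm/M)$. For integers $s\ge2$, Hurwitz's formula gives
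\[
|L(a,1-s)|=\frac{\Gamma(s)M^{s-1}}{(2\pi)^s}\bigg|\sum_{m\ge1}\frac{\hat a(m)+(-1)^s\hat a(-m)}{m^s}\bigg| .
\]
Take $s=k+n$ with $n$ odd. By assumption the numerators are not all zero, so $|L(a,1-s)|\ge\Gamma(s)C^{-s}$ for large $s$. Also $|\zeta(-n)|\ge n!/(2\pi)^{n+1}$. The expansion diverges, and Corollary~\ref{cor:radial} applies.

A nonzero function is differentially algebraic if and only if its logarithmic derivative is. The statements about products are thus the case $k=2$, and the case $k=3$, $a=1$. The odd $q$-zeta values are the case of odd $k$ and $a=1$.
\end{proof}

\begin{rmk}
The same argument shows how the dichotomy appears in the family $\mu(u,v;\alpha)$. Let $u,v\in\Qz\setminus\Zz$ with $|u-v|<1/2$. For $\alpha=0,-1,-2,\dots$, the function is a continuous $q$-Hermite polynomial times a power of $q$ \cite{ST}, so (4) holds. For $\alpha=1$, Zwegers' transformation formula \cite[Proposition~1.5]{Zw} writes $\mu(u,v;1)$ at $\tau=\ii t$ as a closed function plus
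\[
\frac1{2\ii}\int_\Rz e^{-\pi ty^2}\,\frac{\cosh2\pi(u-v)y}{\cosh\pi y}\,dy .
\]
The $n$th coefficient in the expansion of this integral has absolute value at least $(2n)!\,C^{-n}/n!$ for $n\geq1$. So the integral is not closed, and (4) fails.
\end{rmk}

\section{Remarks for further studies}\label{sec:5}

The algebra $\cW$ is larger than the algebra of quasimodular forms on congruence subgroups. It contains, for instance, Eichler integrals of integer weight and solutions of Fuchsian equations in $j$ with infinite monodromy. Our proof makes no use of the integrality of the coefficients of \eqref{eq:series}, and it does not decide which of these functions really occur in Theorem~\ref{thm:main}(4). In view of the unbounded denominators theorem \cite{CDT}, we expect that congruence quasimodular forms suffice.

We have proved only one direction of the test in Corollary~\ref{cor:radial}. It would be interesting to know whether an element of $\cE$ that is closed at every root of unity must satisfy (4).

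Finally, Theorem~\ref{thm:main} characterizes the modular series but does not list them. It would be desirable to determine the torsion points at which $\mu(u,v;\alpha)$ is differentially algebraic for nonintegral $\alpha$, and to relate the finiteness of $\fg$ for a Nahm sum to the Bloch group condition of \cite{CGZ}.

\end{document}
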